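# Graded decorated marked surfaces: all spherical objects and all stability conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal D_N$ be the Calabi-Yau-$N$ category of a graded decorated surface, where $N$ is the formal degree $\mathbb X$ or an integer other than $1$. We show that every spherical object of $\mathcal D_N$ comes from a closed arc, that the group generated by all spherical twists is the braid twist group, and that the $\mathbf q$-intersection formula holds for all admissible curves. The classification fails for $N=1$. As an application, the space of stability conditions on the Calabi-Yau-3 category of any unpunctured marked surface is connected.

## Introduction

This paper removes the reachability hypothesis from the main theorem of Ikeda–Qiu–Zhou [IQZ] and extends that theorem to every arc system and every Calabi-Yau dimension except $1$. The same method shows that, for unpunctured surfaces, the component of stability conditions described by Bridgeland–Smith [BS] is the only one.

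### Reachability in Fukaya type categories

A string model assigns objects to curves. For the topological Fukaya categories of [HKK], all indecomposable objects arise from curves with local systems. For the Calabi-Yau categories of [BS, IQZ] this is false in general. One therefore usually restricts to the *reachable* spherical objects, and to the *principal* component of the space of stability conditions. We show that nothing is lost by these restrictions.

### Previous works

- Khovanov–Seidel [KS] proved faithfulness of the braid action and the intersection formula for discs. Nordskova–Volkov [NV] proved faithfulness in type ADE for all $N\ne1$.
- Qiu and Qiu–Zhou [Q, QZ1] treated reachable spherical objects of unpunctured surfaces for $N=3$.
- The Calabi-Yau-$\mathbb X$ version is Theorem A of [IQZ]. It concerns one suitably chosen arc system and reachable objects. Its twist group is taken modulo the autoequivalences fixing those objects, and its intersection formula requires one of the curves to be a closed arc.
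- Christ [C] computed morphisms between curve objects for $n$-angulated surfaces. Christ–Haiden–Qiu [CHQ] described components of stability spaces of graded Brauer graph algebras.
- Classifications of all spherical objects, and connectedness of stability spaces, are known in Dynkin cases [AS, AMY, BDL] and in affine type A for $N=2$ [IU, IUU]. Takeda [T] determined all stability conditions on the Fukaya categories of fully stopped surfaces.
- Keating–Smith–Wemyss [KSW, §4] use a classification result for Lagrangian spheres in the threefolds attached to marked surfaces. They note that the corresponding stability space is not known to be connected.

### Completeness of the string model

The category $\mathcal D_N$ is defined in §1 from a graded decorated surface $\mathbf S_\triangle$ and a spine, such as the dual of any full formal arc system. For $N=\mathbb X$ this includes the categories of [IQZ]. An object $X$ is *spherical* if $\dim^{\mathbf q}\operatorname{Hom}^*(X,X)=1+\mathbf q^N$. Let $\operatorname{ST}(\mathcal D_N)\subset\operatorname{Aut}\mathcal D_N$ be generated by the twists of all spherical objects.

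**Theorem A.** *Let $N\in\mathbb Z\cup\{\mathbb X\}$ with $N\neq1$. The following hold for every spine.*

1. *The map $\alpha\mapsto X_\alpha$ is a bijection from graded closed arcs to isomorphism classes of spherical objects of $\mathcal D_N$.*
2. *It induces an isomorphism $\operatorname{BT}(\mathbf S_\triangle)\cong\operatorname{ST}(\mathcal D_N)$ sending braid twists to spherical twists.*
3. *For all graded admissible curves, $\operatorname{Int}^{\mathbf q}(\gamma,\eta)=\dim^{\mathbf q}\operatorname{Hom}^*(X_\gamma,X_\eta)$.*

*For $N=1$, statement (3) holds and statement (1) fails.*

**Theorem B.** *For an integer $N\ge2$, every stability condition on $\mathcal D_N$ can be rotated so that its heart has finite length, with simples given by the edges of a spine. If $\mathcal D_3(\mathbf S)$ is the Calabi-Yau-3 category of an unpunctured marked surface, then $\operatorname{Stab}\mathcal D_3(\mathbf S)$ is connected.*

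Combined with King–Qiu [KQ2], this shows that the whole space $\operatorname{Stab}\mathcal D_3(\mathbf S)$ is simply connected.

The proofs write the Ext-algebra of the simples as $A/zA$, where $A$ is an infinite-dimensional gentle algebra and $\deg z=N$. The obstructions to lifting an object to $A$ have degrees $2-kN$ with $k\ge1$. They vanish for spherical objects, and over $A$ every object is described by curves.

Lifting of tilting complexes goes back to Rickard [R]. For ribbon graph orders and Brauer graph algebras, see Gnedin [G] and Eisele [E]. Haiden [H] transfers stability conditions from a surface category to a Calabi-Yau-3 category; we transfer them in the opposite direction.

### Contents

In §1 we define the categories, and in §2 we describe strings on the universal cover. Parts (3), (1) and (2) of Theorem A are proved in §3, §4 and §5 respectively. Theorem B is proved in §6.

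## 1. Categories from graded decorated surfaces

The ground field $\mathbf k$ is algebraically closed. Degrees lie in $\mathbb Z$ if $N\in\mathbb Z$, and in $\mathbb Z\oplus\mathbb Z\mathbb X$ if $N=\mathbb X$. In signs, $\mathbb X$ counts as even.

### 1.1. Graded surfaces and curves

Let $\mathbf S$ be a compact connected oriented surface with non-empty boundary, and $\triangle$ a non-empty finite set of interior points, called decorations. A *grading* is a line field on $\mathbf S\setminus\triangle$, together with an infinite cyclic cover (the log surface) if $N=\mathbb X$.

As in [IQZ, §2], each clockwise angle between graded curves has an index. Indices add under concatenation of angles, and a half turn at a crossing has index $1$. We require a full turn at each decoration to have index $N$.

A *curve* is a non-trivial homotopy class of unoriented paths between decorations, with interior in $\mathbf S\setminus\triangle$. Curves are always put in minimal position. A *closed arc* is a curve with distinct endpoints and no self-crossing. A curve is *admissible* if no self-crossing cuts off a loop freely homotopic to a small circle around a decoration. Put
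$$\operatorname{Int}^{\mathbf q}(\gamma,\eta)=\sum_{\text{ends}}\mathbf q^{\operatorname{ind}}+(1+\mathbf q^{N-1})\sum_{\text{crossings}}\mathbf q^{\operatorname{ind}}.$$
The first sum runs over pairs consisting of an end of $\gamma$ and an end of $\eta$ at the same decoration. In both sums, $\operatorname{ind}$ is the index of the smallest clockwise angle from $\gamma$ to $\eta$. If the underlying curves agree, $\eta$ is replaced by a parallel copy.

The braid twist $b_\alpha$ of a closed arc $\alpha$ acts on graded curves, leaving gradings unchanged away from $\alpha$. Its direction is fixed as follows: if $\beta$ is a closed arc meeting $\alpha$ only in one endpoint, then $b_\alpha(\beta)$ is obtained by smoothing the clockwise angle from $\alpha$ to $\beta$.

The braid twists generate the subgroup $\operatorname{BT}(\mathbf S_\triangle)$ of the surface braid group $\operatorname{SBr}(\mathbf S_\triangle)$. Adding up the strands of a braid gives a homomorphism $\operatorname{AJ}\colon\operatorname{SBr}(\mathbf S_\triangle)\to H_1(\mathbf S)$. By [BMQS, Lemma 5.7],
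$$\operatorname{BT}(\mathbf S_\triangle)=\ker\operatorname{AJ}\qquad\text{if }|\triangle|\ge2.\tag{1.1}$$

### 1.2. Two algebras

A *spine* is an embedded graph $G$ with vertex set $\triangle$ and at least one edge, with graded edges, such that $\mathbf S$ is a regular neighbourhood of $G$. For a half-edge $h$, let $a_h$ be the *corner* from $h$ to the next half-edge $h^+$ in clockwise order, and let $c_h$ be the full turn from $h$ to itself. Up to homotopy, the grading of the surface is determined by the indices of the corners. These can be arbitrary, subject to having sum $N$ at each vertex.

Let $A$ be the graded algebra spanned by one idempotent for each edge and by all positive clockwise angles, of any size, between half-edges at a common vertex. The degree of an angle is its index. Angles multiply by concatenation, from right to left, when their half-edges match, and have product zero otherwise. We complete each graded piece with respect to the size of angles, which changes nothing unless $N=0$.

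Choose scalars $\varepsilon_h\in\mathbf k^\times$ and put
$$z=\sum_h\varepsilon_hc_h,\qquad B=A/zA,\qquad\mathcal D_N=\operatorname{per}B.$$
The element $z$ has degree $N$ and is not a zero divisor. It satisfies $za=\theta(a)z$, where $\theta$ is the automorphism $a_h\mapsto(\varepsilon_{h^+}/\varepsilon_h)a_h$.

The algebra $B$ is a graded Brauer graph algebra: angles larger than a full turn vanish, and the two full turns of an edge are proportional. Allowing arbitrary $\varepsilon_h$ covers all sign conventions.

**Example 1.1.** (a) Let $N=\mathbb X$, and let $G$ be dual to a full formal arc system. Take $\varepsilon_{h'}=-\varepsilon_h$ on each edge $\{h,h'\}$. Then $B$ is the Ext-algebra of the simples in [IQZ, §2.6], so $\mathcal D_{\mathbb X}$ is the category studied there.

(b) Let $\mathbf T$ be a triangulation of an unpunctured marked surface, with one decoration in each triangle. Let $\Lambda_{\mathbf T}$ be the line field that is parallel to the sides of each triangle and three-pronged at its decoration. Grade the dual spine $\mathbf T^*$ so that the index of a corner is one more than the number of boundary segments it faces.

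The potential of $\mathbf T$ is cubic, so the Ext-algebra of the simples over its Ginzburg algebra has no higher products. This algebra is $B$ for suitable signs $\varepsilon_h$. Hence $\mathcal D_3$ is the category $\mathcal D_3(\mathbf S)$ of [BS, Q].

### 1.3. Complexes and invariant objects

For $R=A$ or $B$, a *complex* is a pair $(P,\delta)$, where $P$ is a finite sum of shifts of modules $eR$ and $\delta$ is a matrix of degree $1$ with $\delta^2=0$. Let $K(R)$ be the homotopy category. Then $\mathcal D_N\subset K(B)$ consists of the summands of complexes with strictly triangular $\delta$.

By Gaussian elimination, each complex is homotopy equivalent to a *minimal* one, in which $\delta$ involves only angles. It follows that the reduction functor $K(A)\to K(B)$, $M\mapsto\overline M$, reflects isomorphisms.

Let $\mathbb T$ be the group of rescalings $a_h\mapsto t_ha_h$ for which $\prod_{h\text{ at }v}t_h$ does not depend on $v$. It is a connected torus, and it acts on $A$, on $B$ and on their complexes. An object $X$ is *invariant* if $tX\cong X$ for all $t\in\mathbb T$. These $t$ always form a subgroup, so it suffices to check the condition on a Zariski neighbourhood of $1$.

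Put $\Theta(P,\delta)=(P,(-1)^N\theta^{-1}\delta)$. Both $\theta$ and the parity automorphism lie in $\mathbb T$, and $(P,-\delta)$ is isomorphic to the twist of $(P,\delta)$ by parity. So $\Theta$ acts on isomorphism classes as an element of $\mathbb T$.

Pairing complementary angles makes $B$ a Frobenius algebra of degree $N$, with Nakayama automorphism in $\mathbb T$. Hence for $X,Y\in\mathcal D_N$ with $X$ invariant, Serre duality reads
$$\operatorname{Hom}^d(X,Y)\cong\operatorname{Hom}^{N-d}(Y,X)^*.\tag{1.2}$$

**Lemma 1.2.** *If $X\in\mathcal D_N$ and $\operatorname{Hom}^1(X,X)=0$, then $X$ is invariant.*

*Proof.* This is Voigt's argument. Write $X=(P,\delta)$. The tangent space at $\delta$ to the variety of differentials on $P$ consists of cocycles of degree $1$. All of these are coboundaries, hence tangent to the $\operatorname{Aut}(P)$-orbit of $\delta$. So the orbit is open, and it contains $t\delta$ for $t$ near $1$. ∎

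For $M,M'\in K(A)$, multiplication by $z$ gives an exact sequence of complexes
$$0\to\mathcal Hom_A(M,\Theta M')[-N]\xrightarrow{\ z\ }\mathcal Hom_A(M,M')\to\mathcal Hom_B(\overline M,\overline{M'})\to0.\tag{1.3}$$

**Lemma 1.3.** *Suppose that $\overline M$ or $\overline{M'}$ is invariant.*

1. *If $\operatorname{Hom}^{d-kN}(\overline M,\overline{M'})=0$ for all $k\ge0$, then $\operatorname{Hom}^d(M,M')=0$.*
2. *The map $\operatorname{Hom}^0(M,M')\to\operatorname{Hom}^0(\overline M,\overline{M'})$ is surjective if $\operatorname{Hom}^{1-kN}(\overline M,\overline{M'})=0$ for all $k\ge1$. It is injective if $\operatorname{Hom}^{-kN}(\overline M,\overline{M'})=0$ for all $k\geq1$.*

*Proof.* The $z$-adic filtration of $\mathcal Hom_A(M,M')$ is complete, and its $k$-th quotient is $\mathcal Hom_B(\overline M,\Theta^k\overline{M'})[-kN]$. By invariance, $\Theta^k$ does not change the cohomology of this quotient. Successive approximation gives (1). For (2), apply (1) to the pair $(M,\Theta M')$ and use (1.3). ∎

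## 2. String model on the universal cover

Let $\Pi=\pi_1(\mathbf S\setminus\triangle)$. The decorations lift to a cyclically ordered set $\widetilde\triangle$ of ideal points of the universal cover. The stabilizer of $v\in\widetilde\triangle$ is generated by the clockwise full turn $g_v$. Curves correspond to $\Pi$-orbits of *chords* $uv$, where $u\ne v$ lie in $\widetilde\triangle$.

The spine lifts to a tree $\widetilde G$ with vertex set $\widetilde\triangle$, and the edges at each vertex are linearly ordered. The algebra $A$ lifts to a graded category whose objects are the edges of $\widetilde G$. Let $\widetilde{\mathcal D}$ be its homotopy category of strictly triangular complexes.

A graded chord $uv$ defines an object of $\widetilde{\mathcal D}$, denoted by the same symbol. Its generators are the edges on the path from $u$ to $v$ in $\widetilde G$, and its differential is the sum of the angles between consecutive edges. The generators are shifted so that these angles have degree $1$, and so that the angle at $u$ between the chord and the first generator has index $0$.

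If the chord lifts a graded curve $\gamma$, its image in $K(A)$ is the *string* $M_\gamma$. Put $X_\gamma=\overline{M_\gamma}$. For admissible curves this is the object of [IQZ, §3]. Rescaling generators shows that strings are invariant.

The next lemma is the familiar model for type A; compare [HKK].

**Lemma 2.1.**

1. *Every object of $\widetilde{\mathcal D}$ is a sum of graded chords, and these are pairwise non-isomorphic.*
2. *For chords $E,F$, the space $\operatorname{Hom}^*(E,F)$ is one-dimensional if they coincide, if they cross, or if $F$ follows $E$ clockwise at a common endpoint. Otherwise it is zero. In the last two cases its degree is the index of the angle. Composites of angle morphisms at one vertex are non-zero.*
3. *The cone of an angle morphism $vu\to vw$ is $uw$. If $i,k,j,l$ are in clockwise order and the crossing from $ij$ to $kl$ has index $0$, there is a non-split triangle $ij\to il\oplus kj\to kl\to ij[1]$ whose first two maps consist of angle morphisms.*
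4. *For $N\in\mathbb Z$, the group $K_0(\widetilde{\mathcal D})$ is the group of degree zero divisors on $\widetilde\triangle$, with $[uv]=\pm(v-u)$. An angle morphism $vu\to vw$ of degree zero joins classes $\pm(u-v)$ and $\pm(w-v)$ with the same sign.*

*Proof.* It suffices to treat a finite subtree. Number its vertices $0,\dots,n$ clockwise. On a disc all line fields are homotopic and the log cover is trivial, so $[\mathbb X]$ only produces independent copies of the category. We may therefore place vertex $i$ at $(i,-i^2)$, draw straight chords, and use a constant line field.

For $i<j$, let $E_{ij}\in D^b(\mathbf kA_n)$ be the cone of $P_i\to P_j$, where $P_0=0$ and $P_1\to\dots\to P_n$ are the indecomposable projectives. The non-zero morphism spaces are
$$\operatorname{Hom}(E_{ij},E_{kl})=\mathbf k\quad(i\le k<j\le l),\qquad\operatorname{Ext}^1(E_{kl},E_{ij})=\mathbf k\quad(i<k\le j<l).$$
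Statements (1)–(4) are standard for these objects.

The edges of the subtree give generators of $D^b(\mathbf kA_n)$, and their graded endomorphism algebra is the corresponding part of the lift of $A$. This algebra has no higher products. Indeed, for a chain of angles at one vertex, the output would have the wrong degree. Any other chain of angles joins two disjoint edges of the tree.

We thus obtain an equivalence with $D^b(\mathbf kA_n)$. By taking successive cones, it sends the graded chord $ij$ to the corresponding shift of $E_{ij}$. ∎

If $E,F$ are lifts of $\gamma,\eta$, the morphism complex decomposes over $\Pi$. In each degree this gives
$$\operatorname{Hom}^d(M_\gamma,M_\eta)=\prod_{g\in\Pi}\operatorname{Hom}^d(E,gF).\tag{2.1}$$
So there is one basis element for each crossing, one for each clockwise angle of any size between ends, and an identity if the underlying curves agree.

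**Corollary 2.2.** *The string $M_\gamma$ determines the graded curve $\gamma$, and $\operatorname{Hom}^*(M_\gamma,M_\gamma)$ is infinite-dimensional. If $N\neq0$, the algebra $\operatorname{Hom}^0(M_\gamma,M_\gamma)$ is local.*

*Proof.* A composite $E\to gF\to E$ of degree zero maps vanishes unless $gF=E$. Applied to the components of an isomorphism and its inverse, this gives the first claim. The second claim follows from (2.1).

For $N\ne0$, the algebra $\operatorname{Hom}^0(M_\gamma,M_\gamma)$ is finite-dimensional and $\Pi$-graded. By the same vanishing, the components with $g\neq1$ span an ideal of codimension one. A long non-zero product of such components would have two initial subproducts of equal $\Pi$-degree. It would then contain a subproduct of $\Pi$-degree $1$, which is zero. So the ideal is nilpotent. ∎

## 3. Intersection formulas

On the cover, $z$ becomes $\sum_vz_v$, where $z_v$ maps each edge $e$ at $v$ to $g_ve$ by a multiple of the full turn. Identify each string with its $\Theta$-twist by rescaling generators. Then $z_v$ defines a class in $\operatorname{Hom}^N(E,g_vE)$ for every chord $E$.

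**Lemma 3.1.** *If $v$ is an endpoint of $E$, this class is a non-zero angle morphism. If $v$ is not an endpoint and $E$ lifts an admissible curve, then $\operatorname{Hom}^*(E,g_vE)=0$.*

*Proof.* In the first case, the paths of $E$ and $g_vE$ in $\widetilde G$ meet only at $v$. So the morphism complex is one-dimensional and spanned by $z_v$.

In the second case, order $\widetilde\triangle\setminus\{v\}$ clockwise starting from $v$. The map $g_v$ preserves this order and moves every point forward. Write $E=xy$ with $x<y$. If $g_vx<y$, then $E$ crosses $g_vE$, which contradicts admissibility. If $y<g_vx$, the chords are disjoint. If $y=g_vx$, then $g_vE$ precedes $E$ at $y$. In both remaining cases Lemma 2.1(2) gives zero. ∎

**Theorem 3.2.** *For every $N$ and all graded admissible curves $\gamma,\eta$,*
$$\operatorname{Int}^{\mathbf q}(\gamma,\eta)=\dim^{\mathbf q}\operatorname{Hom}^*(X_\gamma,X_\eta).$$

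*Proof.* We compute the action of $z$ on the basis (2.1). For $f\colon E\to F$ we have $zf=\sum_vz_vf$. The relation $za=\theta(a)z$ shows that $z_vf$ factors both through $z_v\colon F\to g_vF$ and through $z_v\colon E\to g_vE$. By Lemma 3.1, it vanishes unless $v$ is an endpoint of both chords. Up to non-zero coefficients, $z$ therefore acts as follows:

- it kills each crossing;
- it enlarges each angle at a decoration by a full turn;
- it sends an identity to the sum of the full turns at the two ends.

So $\ker z$ is spanned by the crossings. The cokernel has a basis consisting of the crossings and of the smallest angle for each pair of ends. When the underlying curves agree, the two pairs of equal ends contribute instead the identity and one full turn, as they do for a parallel copy.

By (1.3), a cokernel class of degree $d$ contributes $\mathbf q^d$, and a kernel class of degree $d$ contributes $\mathbf q^{d+N-1}$. The total is $\operatorname{Int}^{\mathbf q}(\gamma,\eta)$. ∎

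## 4. Classification of spherical objects

### 4.1. Lifting

**Proposition 4.1.** *Let $X\in\mathcal D_N$ be invariant. For each $k\geq1$, assume that $\operatorname{Hom}^{2-kN}(X,X)=0$, except that for $(N,k)=(2,1)$ we assume $\operatorname{Hom}^0(X,X)=\mathbf k$ instead. Then $X\cong\overline M$ for some $M\in K(A)$.*

*Proof.* Take $X$ minimal and lift its differential to a matrix $\delta$ over $A$. Suppose that $\delta^2=z^k\omega$, which holds initially with $k=1$. Since $\delta$ commutes with $\delta^2$, we have $\theta^{-k}(\delta)\omega=\omega\delta$. So $\overline\omega$ is a cocycle of degree $2-kN$ from $X$ to $\Theta^kX\cong X$.

Replacing $\delta$ by $\delta+z^k\xi$ changes $\overline\omega$ by the reduction of $\theta^{-k}(\delta)\xi+\xi\delta$, which is an arbitrary coboundary. Hence, if $[\overline\omega]=0$, we can make $\delta^2$ divisible by $z^{k+1}$. These corrections converge by completeness.

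It remains to show that $[\overline\omega]=0$ when $(N,k)=(2,1)$. This class is independent of the lift, and is compatible with direct sums and isomorphisms of complexes. A strictly triangular complex has a strictly triangular lift, and then $\overline\omega$ is strictly triangular. Since $X$ is a summand of such a complex, the composite
$$X\to\Theta X\to\dots\to\Theta^rX$$
of the twists of $[\overline\omega]$ is zero for large $r$. So $[\overline\omega]$ is not invertible. As $\Theta X\cong X$ and $\operatorname{Hom}^0(X,X)=\mathbf k$, it is zero. ∎

### 4.2. Complexes over $A$

The following normal form is a variant of the classifications in [BD, HKK], and the reduction comes from the matrix problems used there. We give a proof because our complexes may be doubly graded and need not be triangular.

For each edge $e=\{h,h'\}$, let $V_e$ be a finite-dimensional graded vector space with two filtrations $F_h,F_{h'}$. Call their non-zero successive quotients *pieces*. Suppose that some disjoint pairs of distinct pieces are *matched* by homogeneous isomorphisms.

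**Lemma 4.2.** *Each $V_e$ is a direct sum of graded subspaces, called nodes, such that every filtration step is a sum of nodes and every matching carries images of nodes to images of nodes.*

*Proof.* Use descending induction on the number of pieces. If no filtration cuts a piece of the other filtration on the same space, take common splittings of the pairs of filtrations. Every piece is then the image of one node, and we are done.

Otherwise a step $K$ of some $F_{h'}$ induces a subspace $0\ne W_1\subsetneq W$ in a piece $W$ of $F_h$. Refine $F_h$ by $W_1$. If $W$ is unmatched, the induction hypothesis finishes the proof. If $\mu\colon W\to W'$ is its matching, refine $W'$ by $\mu W_1$ and match the new pieces by $\mu$.

Nodes for the refined data give decompositions $W=W_1\oplus W_2$ and $W'=\mu W_1\oplus W_2'$. The subspace $\mu^{-1}W'_2$ is the graph of a map $\psi\colon W_2\to W_1$. Identify $W$ with the sum of its nodes, and replace each node $U\subset W_2$ by $(1+\psi)U$.

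The nodes of $W_1$ lie in $K$, while those of $W_2$ do not. So this change preserves both original filtrations, and induces the identity on all their pieces other than $W$. The new nodes are also compatible with $\mu$. ∎

A *band* is a non-zero complex $\bigoplus_{i\in\mathbb Z/m}U_i\otimes e_iA$ whose differential is a sum of $m$ *links*. The $i$-th link joins $U_i$ and $U_{i+1}$, in either direction, and is an isomorphism tensored with an angle. The two link ends at $U_i$ use different half-edges of $e_i$.

**Proposition 4.3.** *Every object of $K(A)$ is a direct sum of strings and bands. If $M$ is a band, then $\operatorname{Hom}^1(M,M)\neq0$, and the spaces $\operatorname{Hom}^*(M,M')$ and $\operatorname{Hom}^*(M',M)$ are finite-dimensional for all $M'\in K(A)$.*

*Proof.* Define $H\supset A$ in the same way as $A$, but with one idempotent for each half-edge. Let $(P,\delta)$ be minimal, and put $Q=P\otimes_AH$ and $\varpi=\sum_ha_h$. Right multiplication by $\varpi$ is injective on $Q$. We have $Q/Q\varpi=\bigoplus_hV_h$, where $V_h$ is a copy of the space $V_e$ of generators of $P$ at the edge $e\ni h$. The submodule $P\subset Q$ consists of the elements whose images in $V_h$ and $V_{h'}$ agree for each edge.

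Let $C_\ell$ and $I_\ell$ be the images in $Q/Q\varpi$ of $\{x:\delta x\in Q\varpi^\ell\}$ and $\{y:y\varpi^\ell\in\delta Q\}$. They give filtrations
$$0=I_0\subset I_1\subset\dots\subset I_\infty\subset C_\infty\subset\dots\subset C_2\subset C_1$$
of the spaces $V_h$. The relation $\delta x=y\varpi^\ell$ gives the Bockstein isomorphisms $C_\ell/C_{\ell+1}\cong I_\ell/I_{\ell-1}$. Apply Lemma 4.2 to these data.

Matched vectors in nodes have lifts $x,y\in Q$ with $\delta x=y\varpi^\ell$ exactly, because an error in $I_{\ell-1}$ is removed by changing $x$ by an element of $Q\varpi$. Vectors in $C_\infty$ lift to cycles, by repeating this correction and using completeness.

Thus each node in $V_e$ has a lift at $h$ and a lift at $h'$, and their sum lies in $Pe$. By Nakayama's lemma these sums give new generators of $P$. In these generators $\delta$ is a sum of links, with at most one link end at each half-edge of each node. The resulting graph is a union of paths and cycles. Paths give sums of strings, and cycles give bands.

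Now let $M$ be a band with link isomorphisms $\mu_i$. For an endomorphism $f$ of degree $1$, let $f_i$ be its coefficient along the $i$-th link. Consider $\sum_i\pm\operatorname{tr}(\mu_i^{-1}f_i)$, with signs given by the directions of the links. For a coboundary $f=\delta f'-f'\delta$, the $i$-th term is the difference of the traces of the idempotent coefficients of $f'$ on $U_i$ and $U_{i+1}$. So the sum vanishes on coboundaries. Every $f$ supported on a single link is a cocycle, and some such $f$ has non-zero sum. Hence $\operatorname{Hom}^1(M,M)\neq0$.

Finally, morphism complexes over $A$ have finite codimension in those over $H$. Over $H$, a band is a sum of cones of angles. Each angle acts injectively, with finite-dimensional cokernel, on the relevant projective $H$-modules. This gives the last claim. ∎

### 4.3. The classification

**Theorem 4.4.** *If $N\neq1$, then $\alpha\mapsto X_\alpha$ is a bijection from graded closed arcs to isomorphism classes of spherical objects.*

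*Proof.* Each $X_\alpha$ is spherical by Theorem 3.2.

Conversely, let $X$ be spherical. It is invariant by Lemma 1.2. For $N\neq1$ and $k\ge1$, the degree $2-kN$ lies in $\{0,N\}$ only when $(N,k)=(2,1)$. So $X\cong\overline M$ by Proposition 4.1.

By Lemma 1.3, $\operatorname{Hom}^*(M,M)$ is concentrated in degrees $0,N,2N,\dots$. This set is closed under addition and does not contain $1$. Hence $M$ has no band summand, and so it is a sum of strings. None of their curves has a self-crossing, since a self-crossing gives classes in two degrees $d$ and $1-d$.

These curves are therefore admissible. By Theorem 3.2, each contributes $2$ to $\dim\operatorname{Hom}^*(X,X)$ if its endpoints differ, and $4$ otherwise. So $M=M_\alpha$ for a single closed arc $\alpha$.

For injectivity, note that $1-kN\notin\{0,N\}$ for $k\ge1$. By Lemma 1.3, an isomorphism $X_\alpha\cong X_\beta$ lifts to an isomorphism $M_\alpha\cong M_\beta$. Corollary 2.2 gives $\alpha=\beta$. ∎

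**Example 4.5.** The theorem fails for $N=1$. Let $C$ be the cuspidal cubic and $p$ a smooth point. The objects $\mathcal O_C$ and $\mathcal O_p$ split-generate $\operatorname{per}C$, and their derived endomorphism algebra is formal [LP]. It is the algebra $B$ of a path with two edges, with $N=1$.

For a smooth point $p'\ne p$, the sheaf $\mathcal O_{p'}$ is spherical and orthogonal to $\mathcal O_p$. But any two closed arcs in a disc with three decorations share an endpoint. By Theorem 3.2, $\mathcal O_{p'}$ does not come from a closed arc.

## 5. Braid twists and spherical twists

Let $N\ne1$. By (1.2), a spherical object $X$ defines the twist autoequivalence [ST]
$$\Phi_X(Y)=\operatorname{Cone}\big(\operatorname{Hom}^*(X,Y)\otimes X\to Y\big).$$
It does not depend on shifts of $X$. It satisfies $\Psi\Phi_X\Psi^{-1}\cong\Phi_{\Psi X}$ for every composite $\Psi$ of twists and their inverses. Write $\Phi_\alpha=\Phi_{X_\alpha}$.

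We may always add decorations. Attach a new leaf to $G$, split the index of the affected corner in any way, and give the corner at the new vertex index $N$. The old algebra has the form $eB^+e$ inside the new algebra $B^+$. So $\mathcal D_N$ becomes a full subcategory of the new category, compatibly with strings and twists.

**Proposition 5.1.** *For all graded closed arcs, $\Phi_\alpha(X_\beta)\cong X_{b_\alpha(\beta)}$.*

*Proof.* We may assume $|\triangle|\geq5$. If the arcs are disjoint, then $\operatorname{Hom}^*(X_\alpha,X_\beta)=0$ and the claim holds.

If they meet only in one endpoint, this space is spanned by the angle morphism. Its cone is the smoothing, by Lemma 2.1(3). The map from $\beta$ to the cone is an angle morphism of degree zero at the other endpoint of $\beta$, so the grading is that of $b_\alpha(\beta)$.

For the remaining cases we split arcs, as in [Q, Lemma 3.14]. Take an embedded path from a decoration $v\notin\beta$ to an interior point of $\beta$, otherwise disjoint from $\beta$ and $\triangle$. Dragging $\beta$ to $v$ along it gives closed arcs $\beta_1,\beta_2$ meeting only at $v$. With suitable numbering and gradings, $\beta=b_{\beta_1}(\beta_2)$. If the claim holds for $\beta_1$ and $\beta_2$, then the previous case gives
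$$\Phi_\alpha X_\beta\cong\Phi_\alpha\Phi_{\beta_1}X_{\beta_2}\cong\Phi_{b_\alpha(\beta_1)}X_{b_\alpha(\beta_2)}\cong X_{b_\alpha(\beta)}.$$

If $\beta$ and $\alpha$ have the same underlying arc, any splitting reduces to the previous case. If they meet in a single crossing and nowhere else, split $\beta$ along one half of $\alpha$, with the same effect.

Otherwise use induction on $|\alpha\cap\beta|\ge2$, counting common endpoints. Call a segment of $\beta$ *inner* if it joins consecutive points of $\alpha\cap\beta$. The arc $\alpha$ and the remaining end segments of $\beta$ form a tree. Start at a decoration $v\notin\alpha\cup\beta$, walk to this tree and then around it, and stop on first meeting an inner segment. Splitting along this path gives two arcs that each meet $\alpha$ in fewer points. ∎

**Theorem 5.2.** *The assignment $b_\alpha\mapsto\Phi_\alpha$ defines an isomorphism $\iota\colon\operatorname{BT}(\mathbf S_\triangle)\to\operatorname{ST}(\mathcal D_N)$.*

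*Proof.* If $|\triangle|=1$, both groups are trivial. Assume $|\triangle|\geq2$.

*Existence.* A relation among braid twists persists when decorations are added, and an isomorphism of functors restricts to $\mathcal D_N$. So here we may take $|\triangle|$ large. Then, by [QZ2, Theorem 4.1], $\operatorname{BT}(\mathbf S_\triangle)$ has a presentation whose generators are braid twists and whose relations are commutation and braid relations between conjugates of generators.

Each such relation has the form $wb_\alpha w^{-1}=b_\beta$, and hence gives $w(\alpha)=\beta$. By Proposition 5.1 and the conjugation formula, the spherical twists satisfy the same relation. This defines $\iota$.

The group $\operatorname{SBr}(\mathbf S_\triangle)$ acts transitively on closed arcs. By (1.1) so does $\operatorname{BT}(\mathbf S_\triangle)$, because $\operatorname{AJ}$ can be adjusted by moving a third decoration in the complement of an arc. By conjugation, $\iota(b_\alpha)=\Phi_\alpha$ for every $\alpha$.

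*Surjectivity* follows from Theorem 4.4.

*Injectivity.* Let $\iota(b)=1$. By Proposition 5.1 and Theorem 4.4, $b$ fixes all graded closed arcs, and so $b^2$ also preserves their orientations. Choose a spine without loops, by sliding ends of loops along other edges. The Alexander method shows that $b^2$ is a product of Dehn twists about boundary components. Moreover, $b^2$ is trivial in the mapping class group of $\mathbf S$.

- If $\mathbf S$ is neither a disc nor an annulus, the boundary twists are independent in that group. So $b^2=1$.
- If $\mathbf S$ is an annulus, then $b^2$ moves all decorations $k$ times around the core. By (1.1), $k=0$.
- If $\mathbf S$ is a disc, then $b^2$ is the $k$-th power of the full twist. It shifts graded arcs by $k$ times the winding number of the boundary, which is $\pm(|\triangle|(N-2)+2)$. This is non-zero for $|\triangle|\ge2$ and $N\neq1$. So $k=0$.

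The mapping class group of $\mathbf S_\triangle$ relative to its boundary is torsion-free. Hence $b=1$. ∎

This completes the proof of Theorem A.

## 6. Stability conditions

Let $N\geq2$ be an integer, and let $\sigma=(Z,\mathcal P)$ be a stability condition on $\mathcal D_N$. As in [BS], we require the support property with respect to a lattice of finite rank. Then only finitely many values $|Z(E)|$, with $E$ stable, lie below any given bound. Every object has a finite filtration by *stable factors* of non-increasing phase $\varphi$.

We first lift $\sigma$ to $\widetilde{\mathcal D}$. We then construct a flat surface from the stable chords and use it to find a gap in their phases.

### 6.1. Passing to the universal cover

**Lemma 6.1.** *The stable factors of an invariant object $X$ are invariant.*

*Proof.* Let $E$ be a stable subobject of the top Harder–Narasimhan factor of $X$. Let $Y$ be the largest subobject of that factor which is an iterated extension of $E$. The triangle $Y\to X\to Y'$ satisfies $\operatorname{Hom}^{\le0}(Y,Y')=0$.

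By semicontinuity, $\operatorname{Hom}^d(tY,Y')=\operatorname{Hom}^d(Y,tY')=0$ for $d=0,-1$ and $t\in\mathbb T$ near $1$. An isomorphism $tX\cong X$ and its inverse therefore extend uniquely to mutually inverse morphisms of triangles. So $Y$ and $Y'$ are invariant.

The non-zero map $tE\to tY\cong Y$ now shows that $\operatorname{Hom}^0(tE,E)\ne0$ for all $t$. At $t=1$ this space has dimension one. So the two differentials adjacent to degree zero in $\mathcal Hom(tE,E)$ have constant rank near $t=1$. The identity then extends to a family of cocycles, which are invertible near $t=1$. Thus $E$ is invariant, and we conclude by induction applied to $Y'$. ∎

Call a graded chord *stable* if its image in $\mathcal D_N$ is stable. Give it the phase and central charge of that image.

**Proposition 6.2.** *The stable chords are the stable objects of a stability condition on $\widetilde{\mathcal D}$.*

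*Proof.* Let $E,F$ be stable chords with $\varphi(E)\ge\varphi(F)$. By (2.1) and Lemma 1.3(2), a non-zero map $E\to F$ remains non-zero in $\mathcal D_N$. It is then an isomorphism there, and hence in $\widetilde{\mathcal D}$. It remains to filter each non-zero $\widetilde M\in\widetilde{\mathcal D}$ by stable chords of non-increasing phase.

Let $M$ be the image of $\widetilde M$ in $K(A)$, and let $E_1,\dots,E_r$ be the stable factors of $\overline M$ in order. They are invariant by Lemma 6.1. By Proposition 4.1 they lift to objects $M_i$, which we choose equal whenever the $E_i$ are isomorphic. Each $M_i$ is a string or a band.

By Lemma 1.3, we have $\Theta M_i\cong M_i$, and the map $E_1\to\overline M$ lifts. Passing to the cone and repeating gives a filtration of $M$ with factors $M_1,\dots,M_r$.

*Claim.* Suppose that $E_i\not\cong E_j$, that $\varphi(E_i)\le\varphi(E_j)$, and that $M_i$ or $M_j$ is a band. Then $\operatorname{Hom}^1(M_i,M_j)=0$.

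Indeed, $\operatorname{Hom}^*(M_i,M_j)$ is finite-dimensional by Proposition 4.3. If it is non-zero, let $d$ be its top degree. Then $z$ kills this degree, so (1.3) gives $\operatorname{Hom}^{d+N-1}(E_i,E_j)\neq0$. By (1.2), $\operatorname{Hom}^{1-d}(E_j,E_i)\ne0$. Stability forces $d\le0$, which proves the claim.

Suppose that $M_1$ is a band. By the claim, all its copies can be moved to the beginning of the filtration, and their extension splits off as a summand $W$ of $M$. The space $\operatorname{Hom}^*(W,W)$ is finite-dimensional. Since $M$ is a sum of strings, this contradicts Corollary 2.2 and the Krull–Schmidt theorem.

So $M_1$ is a string. By (2.1), some chord lifting it has a non-zero map to $\widetilde M$. By Lemma 1.3(2), this map remains non-zero in $\mathcal D_N$, where it embeds $E_1$ in the top Harder–Narasimhan factor. The image of its cone has $r-1$ stable factors, of phase at most $\varphi(E_1)$. We conclude by induction on $r$. ∎

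**Lemma 6.3.** *Let $E\to C\to F\to E[1]$ be a non-split triangle in $\widetilde{\mathcal D}$, with $E,F$ stable and $0<\varphi(F)-\varphi(E)<1$. Then all stable factors of $C$ have phases strictly between $\varphi(E)$ and $\varphi(F)$.*

*Proof.* The phases lie in the closed interval. A stable quotient of $C$ of phase $\varphi(E)$ receives no non-zero map from $F$. So it receives an isomorphism from $E$, which splits the triangle. The other endpoint is excluded dually. ∎

### 6.2. Geodesics

The *$\sigma$-angle* of a non-zero morphism $E\to F[d]$ between different stable chords is $\varphi(F)+d-\varphi(E)$. It is positive and independent of the gradings. Two adjacent $\sigma$-angles at a crossing add up to $1$.

Draw the chords under consideration in the planar model of Lemma 2.1. An embedded polygon with $n$ corners and with sides along stable chords satisfies
$$\sum(\text{interior }\sigma\text{-angles})=n-2.\tag{6.1}$$
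To see this, note that each Euclidean angle, divided by $\pi$, is given by the same expression with Euclidean phases in place of $\varphi$. The differences cancel around the polygon.

A *geodesic* is a path of stable chords, without backtracking, in which consecutive chords make $\sigma$-angle at least $1$.

**Lemma 6.4.** *Any two points of $\widetilde\triangle$ are joined by a geodesic, and geodesics are embedded. If both ends of a geodesic lie on one closed side of a stable chord, then so does the whole geodesic.*

*Proof.* The classes of the stable factors of $uv$ add up to $\pm(v-u)$. So these factors contain a path from $u$ to $v$. By the support property, some path of stable chords from $u$ to $v$ minimizes $\sum|Z|$.

Suppose two consecutive chords of this path make $\sigma$-angle less than $1$. Grade them so that the angle morphism $E\to F$ has degree zero. Its cone $C$ joins their outer endpoints. Apply Lemma 6.3 to $F\to C\to E[1]$. The charges of the stable factors of $C$ lie strictly inside the cone spanned by $Z(F)$ and $Z(E[1])$, and their sum is $Z(F)+Z(E[1])$. Their total length is therefore less than $|Z(F)|+|Z(E)|$. This gives a shorter path, a contradiction. So the minimizing path is a geodesic.

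Suppose a geodesic meets itself, or two geodesics have disconnected intersection. We then find an embedded polygon in which all but at most two corners are corners of a geodesic. These lie on the convex boundary, so their interior $\sigma$-angles are at least $1$. The remaining angles are positive, which contradicts (6.1). A stable chord is itself a geodesic, so the last assertion follows. ∎

A stable chord does not cross its $\Pi$-translates, since the $\sigma$-angle would be an integer in $(0,1)$. Choose a maximal $\Pi$-invariant set $\mathcal T$ of pairwise non-crossing stable chords, ignoring gradings. It has finitely many orbits, as these are disjoint non-homotopic arcs on $\mathbf S$. By Lemma 6.4 and maximality:

$(*)$ If a chord $uv$ crosses no member of $\mathcal T$, then a geodesic from $u$ to $v$ consists of members of $\mathcal T$.

**Lemma 6.5.** *Every polygon with sides in $\mathcal T$ is triangulated by $\mathcal T$. Every stable chord $E\notin\mathcal T$ is a diagonal of such a polygon.*

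*Proof.* If the first assertion fails, there is such a polygon with at least four sides and no diagonal in $\mathcal T$. By (6.1), at least three of its $\sigma$-angles are less than $1$. Two of these corners are non-adjacent; choose a diagonal separating them. By $(*)$ and Lemma 6.4, a geodesic joining the ends of this diagonal runs along the boundary of the polygon. It then passes through one of the two corners, which is impossible.

For the second assertion, $E$ crosses finitely many members $e_1,\dots,e_m$ of $\mathcal T$, with $m\geq1$. Let $x,x'$ be cyclically consecutive among the endpoints of $E,e_1,\dots,e_m$. The interval $[x,x']\subset\widetilde\triangle$ is the intersection of the closed sides of these chords that contain it.

A member of $\mathcal T$ with an endpoint in the interior of $[x,x']$ crosses none of $E,e_1,\dots,e_m$. So both its endpoints lie in $[x,x']$. Thus $xx'$ crosses no member of $\mathcal T$. A geodesic from $x$ to $x'$ therefore lies in $\mathcal T$, and it has its vertices in $[x,x']$ by Lemma 6.4. Together these geodesics bound the required polygon. ∎

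### 6.3. A gap in the phases

**Proposition 6.6.** *The phases of stable chords are not dense in $\mathbb R$.*

*Proof.* By Lemma 2.1(4), there is a map $D\colon\widetilde\triangle\to\mathbb C$ with $Z(v-u)=D(v)-D(u)$. For an angle morphism $vu\to vw$ of degree zero,
$$\frac{Z(vw)}{Z(vu)}=\frac{D(w)-D(v)}{D(u)-D(v)}.\tag{6.2}$$
By (6.1) and (6.2), $D$ sends the triangles of $\mathcal T$ to non-degenerate Euclidean triangles, all with the same orientation.

Glue these triangles along their common edges and divide by $\Pi$. This gives a compact flat surface $\Sigma$, possibly empty or disconnected. Unoriented directions are well defined on $\Sigma$, because $Z$ is $\Pi$-invariant. Every component of $\Sigma$ has a boundary edge. Otherwise, with its vertices removed, it would be open and closed in $\mathbf S\setminus\triangle$ while missing $\partial\mathbf S$.

Let $E=ij$ be a stable chord outside $\mathcal T$. By Lemma 6.5, it passes through a strip of triangles. For each edge $kl$ that it crosses, apply Lemma 6.3 to the triangle $ij\to il\oplus kj\to kl$. Both $Z(il)/Z(ij)$ and $Z(kj)/Z(ij)$ lie in the open upper half-plane. By (6.2), $D(k)$ and $D(l)$ lie strictly on opposite sides of the line through $D(i)$ and $D(j)$.

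The segment from $D(i)$ to $D(j)$ therefore runs through the developed strip. So $E$ gives a straight segment in $\Sigma$ of direction $Z(E)$, which joins two vertices and meets no other vertex.

Fold each boundary edge of $\Sigma$ at its midpoint. This gives closed half-translation surfaces, on which we mark the vertices and the midpoints. All but countably many directions contain no saddle connection. In such a direction, every ray from a vertex is dense in its component [MT, Theorem 1.8]; see also [S, §11].

Fix such a direction, different from those of $\mathcal T$. Each of the finitely many rays from vertices of $\Sigma$ in this direction reaches the interior of a boundary edge transversally, before meeting any vertex. The same then holds in all nearby directions. These directions contain no stable chord. ∎

Call a spine *positive* if all its corners have index at least $1$.

**Theorem 6.7.** *After a rotation of $\sigma$, the heart $\mathcal P(0,1]$ has finite length, and its simples are the objects $X_e$ for the edges $e$ of a positive spine.*

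*Proof.* Rotate $\sigma$ so that no stable chord has phase near an integer. Then $\operatorname{Im}Z$ has a positive lower bound on the non-zero objects of the heart of $\widetilde{\mathcal D}$. So this heart has finite length, and its simples form a $\Pi$-invariant set of chords.

Distinct simples have no morphisms of degree $\le0$. Hence they do not cross, and the angles between them have positive index. Their classes form a basis of $K_0(\widetilde{\mathcal D})$, so they form a tree with vertex set $\widetilde\triangle$. Its quotient is an embedded graph $G'\subset\mathbf S$. Since $G'$ lifts to a tree, its complement consists of boundary annuli. Thus $G'$ is a positive spine.

The objects $X_e$, for $e\in G'$, lie in $\mathcal P(0,1]$. By Theorem 3.2, $\operatorname{Hom}^0(X_e,X_{e'})$ is $\mathbf k$ for $e=e'$ and zero otherwise. Their extension closure $\mathcal H$ is therefore a finite length subcategory with these simples, closed under kernels and cokernels.

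The objects with all cohomology in $\mathcal H$ form a thick subcategory. It contains the image of $\widetilde{\mathcal D}$, so it is all of $\mathcal D_N$. Hence $\mathcal H=\mathcal P(0,1]$. ∎

### 6.4. Connectedness for $N=3$

We return to Example 1.1(b). A triangulation of $\mathbf S_\triangle$ has one decoration in each triangle, and flips are the forward and backward flips of [Q].

**Theorem 6.8.** *The space $\operatorname{Stab}\mathcal D_3(\mathbf S)$ is connected.*

*Proof.* The stability conditions with a given finite heart form a connected set. Rotations and simple tilts do not change the component [BS, §7]. By Theorem 6.7, it suffices to connect the heart of any positive spine $G'$ to a shift of the heart of $\mathbf T^*$ by simple tilts.

*Step 1: from spines to triangulations.* Draw an arc across each edge of $G'$, and place $d-1$ boundary segments opposite each corner of index $d$. The indices at a decoration add up to $3$, so each decoration lies in a triangle.

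The number $\sum(d-1)$ of segments on a boundary component is determined by the winding number of $\Lambda_{\mathbf T}$ along that component. So it is the same as for $\mathbf T$. We obtain a triangulation $\mathbf T'$ of $\mathbf S_\triangle$ dual to $G'$. The line fields $\Lambda_{\mathbf T'}$ and $\Lambda_{\mathbf T}$ are homotopic, since they give the same corner indices on $G'$.

The simple tilt at $X_e$ shifts $X_e$ and replaces the other simples by their universal extensions with $X_e$ [KQ1, Proposition 5.4]. By Lemma 2.1(3), this slides along $e$ the ends that form the corresponding corners of index $1$ with $e$. As in [Q], the resulting graded spine is dual to the flipped triangulation. It therefore suffices to connect $\mathbf T'$ to $\mathbf T$ by flips.

*Step 2: line fields relative to the boundary.* Replace each marked point by a short boundary interval transverse to the line field. The line fields of all triangulations then have the same boundary values, making one half turn relative to $\partial\mathbf S$ per marked point.

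Consider line fields with these boundary values and with index $3$ at each decoration. Their homotopy classes relative to $\partial\mathbf S$ form a torsor under $H^1(\mathbf S,\partial\mathbf S)\cong H_1(\mathbf S)$. We use three facts.

- A flip does not change the class, because the change is supported in a disc.
- Rotating a collar of a boundary component $\partial_i$ by one marked point does not change the dual spine. It inserts one half turn across the collar, and so changes the class by $\pm[\partial_i]$.
- A surface braid $b$ changes the class by $\pm\operatorname{AJ}(b)$. Indeed, moving a three-pronged singularity across a path changes the winding number of that path by one half turn.

*Step 3: conclusion.* The classes $[\partial_i]$ generate the kernel of $H^1(\mathbf S,\partial\mathbf S)\to H^1(\mathbf S)$. After rotating collars, we may therefore assume that $\Lambda_{\mathbf T'}$ and $\Lambda_{\mathbf T}$ agree relative to the boundary.

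Any two triangulations of the undecorated surface are related by flips [Ha]. So flips take $\mathbf T'$ to $b(\mathbf T)$ for some surface braid $b$. Step 2 gives $\operatorname{AJ}(b)=0$, and then $b\in\operatorname{BT}(\mathbf S_\triangle)$ by (1.1).

This group is generated by the twists $b_e$ with $e\in\mathbf T^*$, by [Q, Proposition 4.13] and [QZ1, Proposition 2.3]. Each $b_e^{\pm1}(\mathbf T)$ is obtained from $\mathbf T$ by two flips in the same quadrilateral. Hence $b(\mathbf T)$ is connected to $\mathbf T$ by flips. ∎

Theorems 6.7 and 6.8 together prove Theorem B.

### 6.5. Further study

For $N\geq4$, Theorem 6.7 reduces connectedness of $\operatorname{Stab}\mathcal D_N$ to a question about positive spines, which we do not settle. Punctured surfaces are also not treated here, since their Ext-algebras have higher products in general.
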